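\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\Ncal}{\mathscr{N}}
\newcommand{\Zcal}{\mathscr{Z}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}
\title{A Diophantine definition of the rationals in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11U09; Secondary: 11U05, 11G05, 12L12}
\keywords{Diophantine sets, function fields, elliptic curves, norm forms}

\begin{abstract}
Garcia-Fritz and Pasten deduced from two conjectures on elliptic surfaces that $\Q$ is Diophantine in $\Q(z)$. We prove unconditionally that $\Q$ and all its listable subsets are Diophantine in every formally real function field and in every function field over a subfield of a $p$-adic field, among others. The main step needs no hypothesis on the base field: every function field of characteristic zero has a Diophantine subset that contains $\Q$ and consists of constants.
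\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field. A subset of $K^m$ is \emph{Diophantine} over $K$ if it is the projection of the set of $K$-solutions of a finite system of polynomial equations with coefficients in $K$. All fields in this note have characteristic zero. A \emph{function field} over $k$ is a finitely generated transcendental extension of $k$, in any number of variables, and its \emph{constants} are its elements algebraic over $k$.

R.\ Robinson \cite{RR} gave a first order definition of $\Q$ in $\Q(z)$. Garcia-Fritz and Pasten \cite{GP} proved that $\Q$, and every listable subset of $\Q$, is Diophantine in $\Q(z)$, assuming a conjecture on the ranks of the fibres of an elliptic surface and a conjecture of Ulmer on rational curves. Their conclusion now follows from the theorem that $\Z$ is Diophantine in $\Q$, proved by Bhargava and Burungale \cite{BB} following ideas of OpenAI \cite{OpenAI}. Indeed, a rational function that satisfies the defining equations of $\Z$ takes integer values at almost all rational points, so it is constant. This specialization argument applies to $k(z)$ when $\Z$ is already Diophantine in $k$. That is known for totally real number fields, and under the $abc$ conjecture for all number fields \cite{BB2,PV}. It is false for many fields $k$, and unknown for many others.

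We prove a result which asks for no definability in the base field. Recall that a field is \emph{large} if every smooth curve over it with one rational point has infinitely many.

\begin{theorem}\label{ThmMain} Let $K$ be a function field over $k$. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $K$ is formally real;
\item[(b)] for some totally imaginary number field $k_0\subseteq k^{\alg}$, the map of Brauer groups $\Br(k_0)\to \Br(kk_0)$ is non-zero;
\item[(c)] $k$ has a large subfield whose relative algebraic closure in $k$ is neither algebraically closed nor real closed.
\end{itemize}
Then $\Z$ and $\Q$ are Diophantine in $K$, and so is every listable subset of $\Q^m$.
\end{theorem}

Condition (b) holds for every subfield of a finitely generated extension of $\Q_p$, in particular for every finitely generated field. For rational function fields we obtain:

\begin{corollary}\label{CoroRational} The conclusion of Theorem \ref{ThmMain} holds for $K=k(z)$ in each of these cases:
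\begin{itemize}
\item[(i)] $k$ is formally real;
\item[(ii)] $k$ is a subfield of a finitely generated extension of $\Q_p$, for some prime $p$;
\item[(iii)] $k$ is algebraic over $\Q$, and some finite extension of $k$ has non-trivial Brauer group;
\item[(iv)] $k$ is large and not algebraically closed.
\end{itemize}
\end{corollary}

Thus $k$ may be any totally real field of finite or infinite degree, any $\Z_p$-extension of a number field, or $\Q(t_1,t_2,\ldots)$. The last example shows that $\Q$ cannot be replaced by $k$ in the conclusion. Any finite set of parameters in $k(z)$ is fixed by the automorphism $t_n\mapsto t_n+z$ for large $n$, so this $k$ is not even first order definable in $k(z)$.

Hilbert's tenth problem was already known to be unsolvable for formally real function fields and for function fields over subfields of $p$-adic fields, by work of Denef \cite{Denef}, Kim and Roush \cite{KR}, Moret-Bailly \cite{MB}, Eisentr\"ager \cite{Eis}, and Degroote and Demeyer \cite{DD}. Those proofs construct a Diophantine \emph{model} of $\Z$ on an elliptic curve. To pass from the model to the subset $\Z\subseteq K$ one needs a Diophantine set of constants containing $\Z$. Such a set is available when $k$ is large, or when $k^\times/(k^\times)^n$ is finite for some $n\ge 2$ \cite{Koe,FG}. Over large fields, Diophantine definitions of valuation rings are due to Becher, Daans and Dittmann \cite{BDD} and to Daans \cite{Daans}. Case (c) is therefore close to what is known, and the substance of Theorem \ref{ThmMain} lies in (a) and (b). The missing set of constants is supplied by the next result, which holds over every base field.

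\begin{theorem}\label{ThmConstants} Let $k$ be any field of characteristic zero and let $K$ be a function field over $k$. There is a set $D\subseteq K$, Diophantine with coefficients in $\Z$, which contains $\Q$ and consists of constants. For function fields of curves, the equations can be chosen to depend only on a bound for the genus.
\end{theorem}

In the case considered in \cite{GP} the equations are short.

\begin{corollary}\label{CoroExplicit} An element $q\in\Q(z)$ is in $\Q$ if and only if there are $x,y,r,s,t\in \Q(z)$ such that
$$
y^2=x^3+x+1,\qquad (b-1)(b^2s^4-1)(b^2t^4-1)=br^2,
$$
where $b$ stands for $x^2\left(7(q^2+q+1)^4+8\right)$.
\end{corollary}

One would like Theorem \ref{ThmMain} to hold for all function fields of characteristic zero, and we do not prove this. Function fields over algebraically closed fields are not covered. For $\C(z)$ the statement would settle Hilbert's tenth problem for that field, which to our knowledge is open. Among the fields $k(z)$ with $k$ a proper subfield of $\Q^{\alg}$, the only cases left are those where $k$ is not large and has cohomological dimension at most one.

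Our one recent input is the criterion for square denominators in \cite{BB}, recalled as Theorem \ref{ThmBB}; the main theorem of \cite{BB} is not used. Predicates of this kind were proposed by Pheidas \cite{Pheidas} and are central in \cite{OpenAI}. The idea of cancelling the prime factors of a polynomial value against a coordinate on an elliptic curve is also taken from \cite{BB}; see \cite{PV} for its use over number fields. Our observation is that over a function field the Riemann--Hurwitz formula can replace the height bounds of those papers, whatever the base field is. The remaining steps adapt Denef's method. Section \ref{SecNorms} gives a test for the order of vanishing at a place, in the tradition of \cite{KR,DD,BDD,Daans}, by perturbing polynomials that are norms. In Section \ref{SecMain} a comparison of differentials takes the place of the rank one theorem of \cite{MB}.


\section{Diophantine sets}

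\subsection{Conventions} Diophantine sets over a field are closed under finite unions, finite intersections, products and projections, and the relation $\ne$ is Diophantine. We use these facts without comment. If $K_1/K$ is finite and $S\subseteq K^m$ is Diophantine over $K_1$, then $S$ is Diophantine over $K$: write the unknowns and the equations in a $K$-basis of $K_1$.

We call $K$ the \emph{function field of a curve over $k$} if $K/k$ is finitely generated of transcendence degree one and $k$ is algebraically closed in $K$. Places of $K$ are trivial on $k$, and their valuations have value group $\Z$.

\subsection{Listable sets} A subset of $\Q^m$ is \emph{listable} if it is recursively enumerable.

\begin{lemma}\label{LemmaListable} If $\Z$ is Diophantine in a field $K$, then so is every listable $T\subseteq\Q^m$. In particular, so is $\Q$.
\end{lemma}
\begin{proof} The set of $(a_1,\ldots,a_m,b)\in\Z^{m+1}$ with $b\ne 0$ and $(a_1/b,\ldots,a_m/b)\in T$ is listable. By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat} it is Diophantine over $\Z$, hence over $K$. Now take quotients.
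\end{proof}


\section{Elliptic curves}

The standard facts on elliptic curves used in this section can be found in \cite{Silverman}.

\subsection{A sequence of curves of positive rank}

\begin{lemma}\label{LemmaSequence} There are odd positive integers $m_0=1,m_1,m_2,\ldots$ such that the elliptic curves
$$
E_i\colon\quad y^2=x^3+m_ix+1
$$
have positive rank over $\Q$ and are pairwise non-isogenous over $\Q^{\alg}$. The curve $E_0$ has no complex multiplication.
\end{lemma}
\begin{proof} Let $m\ge 1$ be odd. On $y^2=x^3+mx+1$ the double of $(0,1)$ has abscissa $m^2/4\notin\Z$, so it has infinite order by the Nagell--Lutz theorem. The $j$-invariant is $6912m^3/(4m^3+27)$, which is non-integral at each prime $p\ge 5$ dividing $4m^3+27$. Infinitely many primes arise in this way as $m$ varies. The finite set of primes where $j$ is non-integral is an invariant of the isogeny class over $\Q^{\alg}$, so infinitely many classes occur. Finally, $j(E_0)=6912/31$ is not an algebraic integer.
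\end{proof}

For a field $K$ we define the Diophantine set
$$
X_i(K)=\{x\in K^\times : x^3+m_ix+1\mbox{ is a square in }K\}.
$$

\begin{lemma}\label{LemmaNoMaps} If $K$ is the function field of a curve of genus at most $g$ over $k$, then $X_i(K)\subseteq k$ for some $0\le i\le g$.
\end{lemma}
\begin{proof} A non-constant element of $X_i(K)$ gives a non-constant morphism from the curve to $E_i$. Then $E_i$ is an isogeny factor of the Jacobian over $k^{\alg}$. The $E_i$ remain pairwise non-isogenous over $k^{\alg}$, so at most $g$ of them are such factors.
\end{proof}

\begin{lemma}\label{LemmaApprox} Let $S$ be a finite set of places of $\Q$, let $B>0$ and let $i\ge 0$. There is $x\in X_i(\Q)$ with $|x|_w>B$ for all $w\in S$.
\end{lemma}
\begin{proof} The group $\prod_{w\in S}E_i(\Q_w)$ is compact. Hence the positive multiples of a rational point of infinite order come arbitrarily close to the neutral element, where $x$ has a pole.
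\end{proof}

\subsection{The formal logarithm}\label{SecLog} Let $\omega=dx/2y$ on $E_0$, and let $u$ be the formal logarithm, so that $du=\omega$. The expansion of $x$ in terms of $u$ is even and begins with $u^{-2}$. Thus
$$
1/x=\xi(u^2)\qquad\mbox{with }\xi(T)\in T+T^2\Q[[T]].
$$
Let $\xi^{-1}$ be the inverse of $\xi$ under composition, and put
$$
\Lambda(c,T)=\xi\left(c^2\xi^{-1}(T)\right)=c^2T+\cdots\in \Q[c][[T]].
$$
We write $\Lambda_M(c,T)\in\Q[c,T]$ for the sum of the terms of degree less than $M$ in $T$.

Suppose that $R$ is a point of $E_0$ over the function field of a curve and that $x(R)$ has a pole at a given place. Then $R$ lies in the formal group, and its logarithm $u_R$ belongs to the maximal ideal of the completed valuation ring. We have
\begin{equation}\label{EqLog}
1/x(R)=\xi(u_R^2),\qquad R^*\omega=du_R,\qquad u_{nR}=nu_R\quad (n\in\Z).
\end{equation}

\subsection{Proportional differentials}

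\begin{lemma}\label{LemmaPeriods} Let $C$ be a smooth projective geometrically connected curve over $k$, and let $P,R\colon C\to E_0$ be morphisms with $P$ non-constant. If $R^*\omega=c\,P^*\omega$ with $c\in k$, then $c\deg(P)\in\Z$.
\end{lemma}
\begin{proof} The data are defined over a finitely generated field, so we may assume $k=\C$. Let $\Omega$ be the period lattice of $\omega$. The periods of $R^*\omega$ lie in $\Omega$. Those of $P^*\omega$ include $\deg(P)\Omega$, because the image of $H_1(C,\Z)$ contains $\deg(P)H_1(E_0,\Z)$. Hence $c\deg(P)\Omega\subseteq\Omega$, and $E_0$ has no complex multiplication.
\end{proof}


\section{Square denominators}

\subsection{The criterion of Bhargava and Burungale} A non-zero rational number has a \emph{square denominator} if all its negative $p$-adic valuations are even. Its \emph{squarefree part} is the squarefree integer in its class modulo squares. The following is the existence half of Lemma 2.2 in \cite{BB}. It is proved there from the theorem of Tian, Yuan and Zhang \cite{TYZ} on congruent numbers.

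\begin{theorem}[Bhargava--Burungale]\label{ThmBB} Let $c\in\Q$ have a square denominator and satisfy $0<c<1$ and $v_2(c)\ge 3$. Suppose that the squarefree part of $c$ is $7$ modulo $8$. Then
$$
(1-c)(s^4-c^2)(t^4-c^2)=\rho^2
$$
has a solution $s,t,\rho\in\Q$.
\end{theorem}

With $b=1/c$ and $r=b^2\rho$, the equation becomes
\begin{equation}\label{EqParity}
(b-1)(b^2s^4-1)(b^2t^4-1)=br^2.
\end{equation}
The other half of that lemma is a computation which works for any discrete valuation.

\begin{lemma}\label{LemmaParity} Let $b,r,s,t$ be elements of a field $K$ satisfying \eqref{EqParity}. Then $b\ne 0$, and there is no valuation $v\colon K^\times\to\Z$ for which $v(b)$ is positive and odd.
\end{lemma}
\begin{proof} For $b=0$ the equation reads $-1=0$. Suppose that $v(b)$ is positive and odd. Then $v(b-1)=0$. If $s\ne 0$ then $v(b^2s^4)\equiv 2\pmod 4$, so $v(b^2s^4-1)=\min\{0,v(b^2s^4)\}$ is finite and even. This conclusion also holds for $s=0$, and likewise for $t$. The left side of \eqref{EqParity} is thus non-zero of even valuation, which is impossible for $br^2$.
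\end{proof}

\subsection{An auxiliary polynomial} For $g\ge 0$ let
$$
F_g(T)=7(T^2+T+1)^{2g+4}+8.
$$

\begin{lemma}\label{LemmaF} The polynomial $F_g$ has $4g+8$ distinct roots. For every $q\in\Q$, the number $F_g(q)$ is positive and its squarefree part is $7$ modulo $8$.
\end{lemma}
\begin{proof} Positivity is clear. The derivative vanishes only at $-1/2$ and at the roots of $T^2+T+1$, and $F_g$ is positive at all these points. For $q\in\Q$, the number $a=q^2+q+1$ satisfies $v_2(a)\le 0$. Therefore $F_g(q)/(7a^{2g+4})\in 1+8\Z_2$, and $F_g(q)$ is $7$ times a square in $\Q_2$.
\end{proof}

\begin{lemma}\label{LemmaRH} Let $K$ be the function field of a curve of genus at most $g$ over $k$, and let $q\in K$ be non-constant. Then $F_g(q)$ has a zero of odd order.
\end{lemma}
\begin{proof} Constant field extensions are unramified, so we may assume that $k$ is algebraically closed. Let $d\ge 1$ be the degree of $q$. Suppose that all zeros of $F_g(q)$ have even order. Then $q$ has at most $d/2$ preimages over each of the $4g+8$ roots of $F_g$, and the Riemann--Hurwitz formula gives
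$$
2g-2\ge -2d+(4g+8)\frac{d}{2}=(2g+2)d,
$$
which is false.
\end{proof}

\subsection{A Diophantine set of constants} For a field $K$, let $D_g(K)$ be the set of $q\in K$ with the following property:
\begin{center}
for each $0\le i\le g$ there are $x\in X_i(K)$ and $r,s,t\in K$ satisfying \eqref{EqParity} with $b=x^2F_g(q)$.
\end{center}
This set is Diophantine, by equations over $\Z$ which depend only on $g$.

\begin{lemma}\label{LemmaD} For every field $K$ we have $\Q\subseteq D_g(K)$. If $K$ is the function field of a curve of genus at most $g$ over $k$, then $D_g(K)\subseteq k$.
\end{lemma}
\begin{proof} Let $q\in\Q$ and $0\le i\le g$. Let $S$ consist of $2$ and the primes $p$ with $v_p(F_g(q))\ne 0$. By Lemma \ref{LemmaApprox} there is $x\in X_i(\Q)$ such that $c=1/(x^2F_g(q))$ satisfies $0<c<1$ and $v_p(c)\ge 3$ for all $p\in S$. For $p\notin S$ the valuation $v_p(c)=-2v_p(x)$ is even, so $c$ has a square denominator. By Lemma \ref{LemmaF} its squarefree part is $7$ modulo $8$. Theorem \ref{ThmBB} now provides $r,s,t\in\Q$.

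For the second assertion let $q\in D_g(K)$, and choose $i\le g$ with $X_i(K)\subseteq k$ by Lemma \ref{LemmaNoMaps}. The witness $x$ for this index is a non-zero constant, so $b$ and $F_g(q)$ have the same divisor. By Lemma \ref{LemmaParity}, $F_g(q)$ has no zero of odd order. Lemma \ref{LemmaRH} gives $q\in k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmConstants}] Let $t_1,\ldots,t_n$ be a transcendence basis of $K/k$, and let $k_j$ be the algebraic closure in $K$ of $k(t_i : i\ne j)$. Then $K$ is the function field of a curve over each $k_j$. If $g$ bounds the genera of these $n$ curves, Lemma \ref{LemmaD} gives
$$
\Q\subseteq D_g(K)\subseteq k_1\cap\cdots\cap k_n.
$$
An element transcendental over $k$ can be exchanged for some $t_j$ in the transcendence basis, and then it does not lie in $k_j$. So the intersection consists of constants.
\end{proof}

Corollary \ref{CoroExplicit} is the case $g=0$, $k=\Q$ of Lemma \ref{LemmaD}. The condition $x\ne 0$ can be omitted there because \eqref{EqParity} forces $b\ne0$.


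\section{Norm forms}\label{SecNorms}

\subsection{Test algebras} Throughout this section $K$ is the function field of a curve over $k$, and $\pfrak$ is a place of $K$ with valuation $v$, residue field $\kappa$ and uniformizer $z\in K$. By Lemma \ref{LemmaNoMaps} we can fix $i$ with $X_i(K)\subseteq k$.

Let $A$ be a finite-dimensional division algebra over a subfield $k_0\subseteq k$. An extension $k'$ of $k_0$ \emph{splits} $A$ if $A\otimes_{k_0}k'$ is a product of matrix algebras over $k'$. We call $A$ a \emph{test algebra at $\pfrak$} if $\kappa$ does not split $A$ and one of the following holds:
\begin{itemize}
\item[(B)] $k_0$ is a number field and $A$ is central over $k_0$;
\item[(L)] $k_0$ is large and $A$ is a Galois field extension of $k_0$.
\end{itemize}
In case (L), a field splits $A$ exactly when it contains a copy of $A$ over $k_0$.

Assume that a test algebra is given. Let $N$ be its reduced norm in case (B) and its norm in case (L). In a basis of $A$ this is a form with coefficients in $k_0$. For an extension $K_1$ of $k_0$, let $\Ncal(K_1)$ be the set of non-zero values of $N$ on $A\otimes_{k_0}K_1$. It is a subgroup of $K_1^\times$ and it is Diophantine over $K_1$.

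We will use that if $\Delta$ is a central division algebra, then the reduced norms from $M_r(\Delta)$ are the same as those from $\Delta$. This follows by row reduction.

\subsection{Valuations of norms}

\begin{lemma}\label{LemmaValNorm} There is an integer $e\ge 2$ which divides $v(h)$ for every $h\in\Ncal(K)$.
\end{lemma}
\begin{proof} The completion of $K$ at $\pfrak$ is isomorphic to $\kappa((z))$ as a $k$-algebra. In case (B) we have $A\otimes_{k_0}\kappa\simeq M_r(\Delta)$, with $\Delta$ a central division algebra over $\kappa$ of degree $e\ge 2$. In case (L) we have $A\otimes_{k_0}\kappa\simeq \Delta^r$, with $\Delta$ a field of degree $e\ge 2$ over $\kappa$. In both cases $h$ is a (reduced) norm from the division ring $\Delta((z))$. A non-zero element of this ring is $z^j$ times a unit of $\Delta[[z]]$, and its (reduced) norm is $z^{je}$ times a unit of $\kappa[[z]]$.
\end{proof}

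\subsection{Constructing norms} Let us say that a monic polynomial $H\in k_0[z]$ is \emph{split} if $k_0[z]/(\pi)$ splits $A$ for each irreducible factor $\pi$ of $H$.

\begin{lemma}\label{LemmaPerturb} Let $H,U\in k_0[z]$ with $H$ monic and split, and $\deg U<\deg H$. There is $x\in X_i(k_0)$ such that
$$
1-\frac{U}{xH}\in\Ncal(k_0(z)).
$$
\end{lemma}
\begin{proof} It suffices to find $x$ such that $H$ and $H-U/x$ both lie in $\Ncal(k_0(z))$. Note that $H-U/x$ is monic of the same degree as $H$.

\emph{Case} (B). We first show that every split polynomial is in $\Ncal(k_0(z))$. It is enough to treat a monic irreducible $\pi$. Since $k_0[z]/(\pi)$ splits $A$, it embeds in some $M_r(A)$ as a subfield whose degree is the degree of $M_r(A)$; see \cite[\S13.3]{Pierce}. The image $\theta$ of $z$ has reduced characteristic polynomial $\pi$. Thus $\pi$ is the reduced norm of $z-\theta\in M_r(A\otimes k_0(z))$, and so $\pi\in\Ncal(k_0(z))$.

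It remains to make $H-U/x$ split. Let $S$ be the finite set of places $w$ of $k_0$ whose completion $k_{0,w}$ does not split $A$, and fix $w\in S$. For every root $\theta$ of $H$ in $k_{0,w}^{\alg}$, the field $k_{0,w}(\theta)$ splits $A$. When $|x|_w$ is large, each root $\theta'$ of $H-U/x$ is as close as we wish to some root $\theta$ of $H$. Then $k_{0,w}(\theta')\supseteq k_{0,w}(\theta)$. For finite $w$ this is Krasner's lemma. For real $w$ it holds because $\theta$, and hence $\theta'$, is not real.

By Lemma \ref{LemmaApprox} we can take $x\in X_i(\Q)$ large enough at all $w\in S$. Then, for each irreducible factor $\pi$ of $H-U/x$, every completion of the number field $k_0[z]/(\pi)$ splits $A$. By the Albert--Brauer--Hasse--Noether theorem \cite[\S18.4]{Pierce}, that number field splits $A$.

\emph{Case} (L). Let $\Gamma=\Gal(A/k_0)$. For each monic irreducible factor $\pi$ of $H$, the field $k_0[z]/(\pi)$ contains $A$. So $\Gamma$ permutes the monic irreducible factors of $\pi$ in $A[z]$ simply transitively. Choosing one of them for each $\pi$, with the multiplicity of $\pi$ in $H$, we get
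$$
H=\prod_{\sigma\in\Gamma}\sigma H_1=N(H_1)
$$
with $H_1\in A[z]$ monic and the $\sigma H_1$ pairwise coprime.

Let $\tau$ be a new variable. The element $x=\tau^{-2}$ is in $X_i(k_0((\tau)))$, since $1+m_i\tau^4+\tau^6$ is a square. By Hensel's lemma, the factorization of $H$ lifts uniquely to a factorization of $H-\tau^2U$ into monic polynomials over $A[[\tau]]$. By uniqueness $\Gamma$ permutes the lifted factors. Therefore the conditions
$$
x\in X_i,\qquad H-U/x=N(H_2),\qquad H_2\mbox{ monic of degree }\deg H_1
$$
have a solution over $k_0((\tau))$. They form a finite system over $k_0$, whose unknowns include $x$ and the coordinates of the coefficients of $H_2$ in a basis of $A$. A large field $k_0$ is existentially closed in $k_0((\tau))$ by \cite[Proposition 1.1]{Pop}, so the system has a solution over $k_0$.
\end{proof}

\subsection{A substitute for the valuation ring}

\begin{lemma}\label{LemmaV} If there is a test algebra at $\pfrak$, then there is a Diophantine set $V\subseteq K$ with
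$$
\{h\in k_0(z): v(h)\ge 0\}\subseteq V\subseteq\{h\in K : v(h)\ge 0\}.
$$
\end{lemma}
\begin{proof} Fix a monic irreducible $f\in k_0[T]$ such that $k_0[T]/(f)$ splits $A$. Its degree $n$ is at least $2$, because $k_0$ does not split $A$. For $h\in K$ put
$$
a=zh^2,\qquad G_h=\frac{a^n}{zf(a)}.
$$
Here $f(a)\ne 0$, since $a$ is either zero or non-constant. Define
$$
V=\{h\in K : 1-G_h/x\in\Ncal(K)\mbox{ for some }x\in X_i(K)\}.
$$

Suppose that $v(h)<0$. Then $v(a)<0$, so $a^n/f(a)$ is a unit at $\pfrak$ and $v(G_h)=-1$. Every $x\in X_i(K)$ is a non-zero constant, so $v(1-G_h/x)=-1$. By Lemma \ref{LemmaValNorm}, $h\notin V$.

Suppose now that $h\in k_0(z)$ and $v(h)\ge 0$. We may assume $h\ne0$, since $G_0=0$. On $\Pro^1_{k_0}$, the poles of $a^n/f(a)$ are zeros of $f(a)$. Their residue fields contain a root of $f$, so they split $A$. In particular the rational point $z=\infty$ is not such a pole, and $G_h$ vanishes there. At $z=0$ the function $a$ vanishes and $f(a)$ does not, so $G_h$ is regular. Thus $G_h=U/H$ with $H$ monic and split and $\deg U<\deg H$. Lemma \ref{LemmaPerturb} gives $h\in V$.
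\end{proof}


\section{The main result}\label{SecMain}

\subsection{Defining $\Z$ in the function field of a curve}

\begin{theorem}\label{ThmCurve} Let $K$ be the function field of a curve over $k$. If there is a test algebra at some place $\pfrak$ of $K$, then $\Z$ is Diophantine in $K$.
\end{theorem}
\begin{proof} We keep the notation of Section \ref{SecNorms}. Let $V$ be given by Lemma \ref{LemmaV}, and let $D$ be a Diophantine set with $\Q\subseteq D\subseteq k$, given by Lemma \ref{LemmaD}.

Put $d=z^{-3}+z^{-1}+1$. Since $v(d)=-3$, the quadratic extension $K'=K(\sqrt d)$ is ramified at $\pfrak$. So it is again the function field of a curve $C'$ over $k$. Let $\pfrak'$ be the place above $\pfrak$ and let $v'$ be its valuation, so that $v'=2v$ on $K$. The point
$$
P=(1/z,\sqrt d)\in E_0(K')
$$
is a non-constant morphism $C'\to E_0$, say of degree $\delta$. In particular the genus $g'$ of $C'$ is positive. Let $M=g'+1\ge 2$. At $\pfrak'$ the point $P$ lies in the formal group, and by \eqref{EqLog} we have $z=\xi(u_P^2)$ and $v'(u_P)=1$. Hence
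\begin{equation}\label{EqLambda}
\Lambda(c,z)=\xi(c^2u_P^2)\qquad\mbox{for all }c\in k.
\end{equation}

Let $\Zcal$ be the set of non-zero $c\in D$ for which there are $X\in K^\times$ and $Y\in K$ with
\begin{equation}\label{EqZ}
dY^2=X^3+X+1,\qquad \frac{1/X-\Lambda_M(c,z)}{z^M}\in V.
\end{equation}
This set is Diophantine. We claim that
\begin{equation}\label{EqClaim}
\Z-\{0\}\subseteq\Zcal\subseteq \delta^{-1}\Z.
\end{equation}

Let $n$ be a non-zero integer. The point $nP$ is defined over $\Q(z,\sqrt d)$, it is non-zero, and conjugation over $\Q(z)$ changes its sign. So $nP=(X,Y\sqrt d)$ with $X,Y\in\Q(z)$. By \eqref{EqLog} and \eqref{EqLambda}, the expansion of $1/X$ at $z=0$ is $\Lambda(n,z)$. The quotient in \eqref{EqZ}, with $c=n$, is therefore an element of $\Q(z)$ of non-negative valuation, and it lies in $V$. Thus $n\in\Zcal$.

Conversely, let $c\in\Zcal$ with witnesses $X,Y$, and put $R=(X,Y\sqrt d)\in E_0(K')$. We have $c\in k^\times$, and Lemma \ref{LemmaV} gives
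$$
v\left(1/X-\Lambda(c,z)\right)\ge M.
$$
In particular $X$ has a pole at $\pfrak$, so $R$ lies in the formal group at $\pfrak'$. By \eqref{EqLog} and \eqref{EqLambda} we get $v'(\xi(u_R^2)-\xi(c^2u_P^2))\ge 2M$. Since $\xi(T)\in T+T^2\Q[[T]]$, this means that
$$
v'(u_R-cu_P)+v'(u_R+cu_P)\ge 2M.
$$
The two elements $u_R\pm cu_P$ differ by $2cu_P$, which has valuation $1$. So one of them has valuation at most $1$. After replacing $R$ by $-R$ if necessary, we obtain $v'(u_R-cu_P)\ge 2M-1$.

The differential $R^*\omega-cP^*\omega$ is regular on $C'$, and at $\pfrak'$ it is the differential of $u_R-cu_P$. It vanishes there to order at least $2M-2=2g'$. A non-zero regular differential has only $2g'-2$ zeros, so $R^*\omega=cP^*\omega$. Lemma \ref{LemmaPeriods} gives $c\delta\in\Z$, which proves \eqref{EqClaim}.

It follows that
$$
\Z=\{\delta c+j : c\in\Zcal\cup\{0\},\ j\in\{0,1,\ldots,\delta-1\}\},
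$$
and this set is Diophantine.
\end{proof}

\subsection{Constructing test algebras}

\begin{proof}[Proof of Theorem \ref{ThmMain}] By Lemma \ref{LemmaListable} it suffices to define $\Z$. In case (b) we may replace $K$ and $k$ by the finite extensions $Kk_0$ and $kk_0$, so we assume $k_0\subseteq k$.

Let $t_1,\ldots,t_n$ be a transcendence basis of $K/k$. Put $k'=k(t_1,\ldots,t_{n-1})$ and let $k''$ be the algebraic closure of $k'$ in $K$. Then $K$ is the function field of a smooth projective curve $C$ over $k''$. By Theorem \ref{ThmCurve} we only need a test algebra at one place of $C$.

(a) Choose an ordering of $K$. Let $R_1$ be the corresponding real closure, and let $R_0$ be the algebraic closure of $k''$ in $R_1$, which is real closed. The curve $C$ has a point over $K\subseteq R_1$. By Tarski's transfer principle it has a point over $R_0$, hence a place with formally real residue field. Hamilton's quaternions over $\Q$ are a test algebra of type (B) at this place.

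(b) Take any place, with residue field $\kappa$, and let $e=[\kappa:k']$. Let $\alpha\in\Br(k_0)$ have non-zero image in $\Br(k)$. Its image in $\Br(k')$ is non-zero too, because $k'/k$ is purely transcendental. Since $k_0$ has no real place, $\Br(k_0)$ is the kernel of the sum map $\bigoplus_w\Q/\Z\to\Q/\Z$, with $w$ running over the finite places \cite[\S18.5]{Pierce}. This group is divisible, so $\alpha=e\beta$ for some $\beta\in\Br(k_0)$. If $\beta$ vanished in $\Br(\kappa)$, corestriction would give $e\beta=0$ in $\Br(k')$, a contradiction. The division algebra in the class $\beta$ is therefore a test algebra of type (B).

(c) Again take any place, and let $e=[\kappa:k']$. Let $k_0$ be the algebraic closure in $k$ of the given large subfield. It is large, being algebraic over a large field \cite[Proposition 1.2]{Pop}. By the Artin--Schreier theorem $k_0^{\alg}/k_0$ is infinite, so there is a finite Galois extension $A/k_0$ of degree greater than $e$. As $k_0$ is algebraically closed in $k'$, we have $[Ak':k']=[A:k_0]>e$. Thus $A$ does not embed in $\kappa$ over $k_0$, and it is a test algebra of type (L).
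\end{proof}

\subsection{Special cases}

\begin{lemma}\label{LemmaPadic} Condition {\rm (b)} of Theorem \ref{ThmMain} holds if $k$ is contained in a finitely generated extension $L$ of $\Q_p$.
\end{lemma}
\begin{proof} Take $k_0=\Q(\sqrt{-1})$ and enlarge $L$ so that it contains $kk_0$. The subfield $k_0\Q_p$ of $L$ is a completion $k_{0,w}$, and $L$ has finite degree $e$ over a purely transcendental extension of it. Choose $\alpha\in\Br(k_0)$ whose invariant at $w$ is not killed by $e$. By corestriction $\alpha$ is non-zero in $\Br(L)$, hence in $\Br(kk_0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroRational}] If $k$ is formally real then so is $k(z)$, which gives (i). Lemma \ref{LemmaPadic} gives (ii). In the remaining cases we may assume that $k$ is not formally real. Then (iv) follows from (c). For (iii), let $k_1/k$ be finite with $\Br(k_1)\ne 0$. A non-zero class comes from a number field $k_0\subseteq k_1$. We can enlarge $k_0$ inside $k_1$ until $kk_0=k_1$ and $-1$ is a sum of squares in $k_0$. Then $k_0$ is totally imaginary and (b) holds.
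\end{proof}

When the constants form a number field, we get a complete description of the Diophantine sets of constants.

\begin{corollary} Let $K$ be a function field over $\Q$ and let $k$ be its field of constants. A subset of $k^m$ is Diophantine over $K$ if and only if it is listable. In particular, $k$ is Diophantine in $K$.
\end{corollary}
\begin{proof} Here listability refers to coordinates in a $\Q$-basis of the number field $k$. By Theorem \ref{ThmMain} and Lemma \ref{LemmaPadic}, the set of coordinate vectors of a listable set is Diophantine over $K$, and hence so is the set itself. Conversely, $K$ is a computable field, so a Diophantine subset of $k^m$ can be listed by searching for solutions.
\end{proof}


\end{document}
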